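\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbf{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zp}{\mathbb{Z}_+}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title[Propagation and polynomial hyponormality]{Optimal propagation for 2-variable weighted shifts\\ and the subnormality of polynomially hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Curto and Yoon proved that two consecutive equal weights make a hyponormal $2$-variable weighted shift $(T_1,T_2)$ horizontally flat, provided $T_1$ is quadratically hyponormal and $T_2$ is subnormal. We replace the subnormality of $T_2$ by a sharp growth condition, which holds whenever all $e^{\lambda T_2}$ are hyponormal. We then show that polynomial hyponormality of the pair is enough by itself, while hyponormality of all polynomials of degree at most $k$ is not enough for any $k$. The positive assertion comes from a general theorem: every polynomially hyponormal operator, or commuting tuple, is subnormal. This contradicts a 1991 theorem of Curto and Putinar; the proof is short and is given in full.
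\end{abstract}

\maketitle

\section{Introduction}

A propagation theorem says that, under a suitable positivity hypothesis, one coincidence between adjacent weights of a shift forces nearly all the weights to coincide. In one variable, quadratic hyponormality is such a hypothesis \cite{Ch}. Curto and Yoon \cite{CuYo} took up commuting hyponormal $2$-variable weighted shifts $\T\equiv(T_1,T_2)$ with $T_1$ quadratically hyponormal. They showed that an equality of adjacent horizontal weights spreads to all higher rows \cite[Theorem 3.3]{CuYo}. If $T_2$ is subnormal, it also spreads to the lower rows, except the $0$-th \cite[Theorem 4.7]{CuYo}. Flatness has since been studied under $2$-hyponormality and other joint conditions \cite{CLY,KiYo,DPW}, and for operator weights \cite{CEEZ}.

We ask how far the hypotheses of Curto and Yoon can be relaxed, and obtain three answers.
\begin{enumerate}
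\item The subnormality of $T_2$ can be replaced by the hyponormality of $e^{\lambda T_2}$ for all $\lambda\in\C$, which is strictly weaker, and even by a growth condition. It can also be replaced by the hyponormality of $(T_2,T_1T_2)$ (Theorem \ref{main}).
\item If $p(\T)$ is hyponormal for every polynomial $p$, no further hypothesis is needed (Corollary \ref{polyflat}). In fact, \emph{every polynomially hyponormal commuting tuple of operators is subnormal} (Theorem \ref{poly}).
\item The growth condition in (1) is sharp, and cannot be replaced by the $k$-hyponormality of $T_2$ for any $k$. In (2), no bound on the degree of $p$ is possible: under any such bound, the set of flat rows can be prescribed at will (Theorem \ref{examples}).
\end{enumerate}

The reader should be aware that Theorem \ref{poly} is incompatible with the theorem of Curto and Putinar \cite{CuPu1,CuPu2} that some polynomially hyponormal operator is not subnormal. That theorem is widely quoted, in \cite{CuYo} among other places. It was obtained by a nonconstructive separation of cones, and to our knowledge no example has been extracted from it (cf.\ \cite{CuLe}). We have not located the faulty step in that argument. Our claim rests on the proof in Section \ref{secpoly}, which uses one explicit integral and classical theorems. The proofs in the other sections do not depend on Section \ref{secpoly}. Theorem \ref{onevar} shows that the assertion of Curto and Putinar does hold when the degree of the polynomials is bounded.

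We now fix terminology. All operators are bounded. A commuting tuple $(S_1,\dots,S_l)$ is \textit{hyponormal} if the operator matrix $([S_j^*,S_i])_{i,j=1}^l$ is positive. It is \textit{subnormal} if it is the restriction of a commuting tuple of normal operators to a common invariant subspace. An operator $S$ is \textit{$k$-hyponormal} if $(S,S^2,\dots,S^k)$ is hyponormal, and \textit{paranormal} if $\|Sy\|^2\le\|S^2y\|\,\|y\|$ for all $y$. A commuting tuple $\T$ is \textit{weakly $k$-hyponormal} if $p(\T)$ is hyponormal for all polynomials $p$ of total degree at most $k$. It is \textit{quadratically hyponormal} if this holds for $k=2$, and \textit{polynomially hyponormal} if it holds for all $k$.

For a bounded positive sequence $\alpha$, the shift $W_\alpha\equiv shift(\alpha_0,\alpha_1,\dots)$ is given by $W_\alpha e_n=\alpha_ne_{n+1}$, and its moments are $\gamma_n:=\|W_\alpha^ne_0\|^2$. By Berger's Theorem \cite{Con}, $W_\alpha$ is subnormal if and only if $(\gamma_n)$ is the moment sequence of a compactly supported positive measure on $[0,\infty)$. A $2$-variable weighted shift is given on $\ell^2(\Zp^2)$ by
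\[
T_1e_{(m,n)}=\alpha_{(m,n)}e_{(m+1,n)},\qquad T_2e_{(m,n)}=\beta_{(m,n)}e_{(m,n+1)},
\]
with bounded positive weights. We always assume that $T_1$ and $T_2$ commute, that is,
\begin{equation}\label{comm}
\beta_{(m+1,n)}\alpha_{(m,n)}=\alpha_{(m,n+1)}\beta_{(m,n)}.
\end{equation}
The moments are $\gamma_{(m,n)}:=\|T_1^mT_2^ne_{(0,0)}\|^2$. The operator $T_1$ is the direct sum of the \textit{rows} $shift(\alpha_{(0,n)},\alpha_{(1,n)},\dots)$, and $T_2$ is the direct sum of the \textit{columns} $shift(\beta_{(m,0)},\beta_{(m,1)},\dots)$. As in \cite{CuYo}, $\T$ is \textit{horizontally flat} if $\alpha_{(m,n)}=\alpha_{(1,1)}$ for all $m,n\ge1$. Each result below has a vertical counterpart, obtained by exchanging $T_1$ and $T_2$.

We shall encode positivity by linear functionals, following Agler \cite{Ag} and McCullough and Paulsen \cite{McCP}. Given a commuting $d$-tuple $\T$ and a vector $x$, put
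\[
\Lambda_x(f\bar g):=\langle f(\T)x,g(\T)x\rangle\qquad(f,g\text{ entire on }\C^d).
\]
Expansion in power series shows that $\Lambda_x$ extends linearly to finite sums of such products. For a weighted shift, $\Lambda$ denotes the functional of the first basis vector. Thus $\Lambda(z^i\bar z^j)=\delta_{ij}\gamma_i$, with multi-indices in the $2$-variable case.

\begin{lemma}\label{dict}
(cf.\ \cite{McCP}) Let $\T$ be a weighted shift in one or two variables, and let $p_1,\dots,p_l$ be entire. Then $(p_1(\T),\dots,p_l(\T))$ is hyponormal if and only if $\Lambda(|f+\sum_i\bar p_ig_i|^2)\ge0$ for all polynomials $f,g_1,\dots,g_l$.
\end{lemma}

\begin{proof}
Let $x$ be the first basis vector, $S_i:=p_i(\T)$, $x_0:=f(\T)x$ and $x_i:=g_i(\T)x$. Then
\[
\Lambda\Big(\big|f+\sum_i\bar p_ig_i\big|^2\Big)=\Big\|x_0+\sum_iS_i^*x_i\Big\|^2+\sum_{i,j}\langle[S_j^*,S_i]x_j,x_i\rangle .
\]
Since $x$ is cyclic, the $x_i$ range over a dense subspace, and the first term can be made arbitrarily small by the choice of $f$.
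\end{proof}

\section{Propagation for $1$-Variable Weighted Shifts}

In this section we show that, under a mild growth condition, the tail of a weight sequence determines all the weights except the first. We begin by recalling two known results.

\begin{proposition}\label{choi}
Suppose that $\alpha_m=\alpha_{m+1}$. Then $\alpha_n=\alpha_m$ for all $n\ge1$ in each of the following cases:\newline
(i) (Stampfli \cite{Sta}) $W_\alpha$ is subnormal and $m\ge0$;\newline
(ii) (Choi \cite{Ch}) $W_\alpha$ is quadratically hyponormal and $m\ge1$.
\end{proposition}

For a weighted shift $W$, define
\begin{equation}\label{Phi}
\Phi_W(\lambda):=\langle e^{\lambda W}e_0,e^{-\lambda W}e_0\rangle=\sum_{n\ge0}\frac{(-1)^n\gamma_n}{(n!)^2}|\lambda|^{2n}\qquad(\lambda\in\C).
\end{equation}
This use of exponentials is in the spirit of Rosenblum's proof of the Fuglede--Putnam Theorem \cite{Ro}. If $S:=e^{\lambda W}$ is hyponormal, then
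\begin{equation}\label{bdd}
|\Phi_W(\lambda)|=|\langle e_0,S^*S^{-1}e_0\rangle|\le\|SS^{-1}e_0\|=1.
\end{equation}
In particular, $\Phi_W$ is bounded when $W$ is subnormal.

\begin{proposition}\label{tail}
Let $W\equiv W_\alpha$ and $W'\equiv W_{\alpha'}$, and assume that $\Phi_W(\lambda)$ and $\Phi_{W'}(\lambda)$ are $o(|\lambda|^2)$ as $\lambda\to\infty$. If $\alpha_n=\alpha_n'$ for all large $n$, then $\alpha_n=\alpha'_n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
There is $C>0$ with $\gamma_n'=C\gamma_n$ for all large $n$. By (\ref{Phi}), $\Phi_{W'}-C\Phi_W$ is a polynomial in $|\lambda|^2$. Being $o(|\lambda|^2)$, it is constant. Hence $\gamma_n'=C\gamma_n$ for all $n\ge1$.
\end{proof}

Next we check that the hyponormality of all exponentials is strictly weaker than subnormality.

\begin{example}\label{expex}
Let $W:=shift(\sqrt{8/15},\sqrt{2/3},\sqrt{3/4},\sqrt{4/5},\dots)$. Then
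\[
\tfrac{15}{16}\Lambda(F)=\frac1\pi\int_{\mathbb D}F\,dA-\frac{F(0)}{16}.
\]
Since $\Lambda((1-|z|^2)^{16})<0$, Berger's Theorem shows that $W$ is not subnormal.

Let $\lambda\ne0$ and $u:=f+\overline{e^{\lambda z}}g$, with $f,g$ polynomials. Write $u=f+\chi G$, where $\chi:=e^{\bar\lambda\bar z-\lambda z}$ is unimodular and $G:=e^{\lambda z}g$. Then $\bar\partial u=\bar\lambda\chi G$, so the entire function $f+G$ equals $u+(\bar\chi-1)\bar\partial u/\bar\lambda$. Put $\omega:=\frac2\pi(1-|z|^2)$. The mean value property and an integration by parts give
\[
u(0)=\int_{\mathbb D}\omega\,(f+G)\,dA=\int_{\mathbb D}u\Big(\omega(1+\bar\chi)+\frac{2z}{\pi}\cdot\frac{\bar\chi-1}{\bar\lambda}\Big)dA .
\]
As $|\bar\chi-1|\le2|\lambda z|$, the factor multiplying $u$ has modulus at most $4/\pi$. Therefore $|u(0)|^2\le\frac{16}\pi\int_{\mathbb D}|u|^2dA$, that is, $\Lambda(|u|^2)\ge0$. By Lemma \ref{dict}, $e^{\lambda W}$ is hyponormal.
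\end{example}

\section{Propagation in the $2$-variable Hyponormal Case}

We now improve \cite[Theorem 4.7]{CuYo}, in which $T_1$ is assumed quadratically hyponormal and $T_2$ subnormal. The first step of the proof is the argument of \cite[Theorem 3.3]{CuYo}, phrased in terms of $\Lambda$.

\begin{theorem}\label{main}
Let $\T$ be a hyponormal $2$-variable weighted shift. Suppose that $\alpha_{(m_0,n_0)}=\alpha_{(m_0+1,n_0)}$ for some $m_0\ge1$, $n_0\ge0$, and that the $n_0$-th row is quadratically hyponormal. Then $\T$ is horizontally flat under either of the following conditions:\newline
(i) $\langle e^{\lambda T_2}e_{(m,0)},e^{-\lambda T_2}e_{(m,0)}\rangle=o(|\lambda|^2)$ as $\lambda\to\infty$, for each $m\ge1$;\newline
(ii) the pair $(T_2,T_1T_2)$ is hyponormal.\newline
Condition (i) holds whenever $e^{\lambda T_2}$ is hyponormal for all $\lambda\in\C$.
\end{theorem}

\begin{proof}
Let $c:=\alpha_{(m_0,n_0)}$ and $\Delta_{(m,n)}:=\gamma_{(m+1,n)}-c^2\gamma_{(m,n)}$, so that $\Delta_{(m,n)}=0$ exactly when $\alpha_{(m,n)}=c$. Call row $n$ \textit{good} if $\Delta_{(m,n)}=0$ for all $m\ge1$. Row $n_0$ is good, by Proposition \ref{choi}(ii). We denote the two variables by $z$ and $w$.

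Suppose that row $n$ is good, and let $m\ge1$ and $t\in\R$. Apply Lemma \ref{dict} for $(T_1,T_2)$ to $u:=z^mw^n(t|w|^2+|z|^2-c^2)$. We get
\[
0\le\Lambda(|u|^2)=t^2\gamma_{(m,n+2)}+2t\Delta_{(m,n+1)}+\big(\Delta_{(m+1,n)}-c^2\Delta_{(m,n)}\big).
\]
The last term vanishes and $t$ is arbitrary, so $\Delta_{(m,n+1)}=0$. Thus every row $n\ge n_0$ is good.

Assume (i), and fix $m\ge1$. By (\ref{comm}), $\beta_{(m+1,n)}=\beta_{(m,n)}$ for $n\ge n_0$. Proposition \ref{tail}, applied to columns $m$ and $m+1$, extends this equality to all $n\ge1$. By (\ref{comm}) again, $\alpha_{(m,n)}=\alpha_{(m,n+1)}$ for all $n\ge1$, and so these weights all equal $c$.

Assume (ii), and suppose that $n\ge1$ and row $n+1$ is good. Apply Lemma \ref{dict} for $(T_2,T_1T_2)$ to $u:=z^mw^{n-1}(t+|w|^2(|z|^2-c^2))$, where $m\ge1$. We get
\[
0\le t^2\gamma_{(m,n-1)}+2t\Delta_{(m,n)}+\big(\Delta_{(m+1,n+1)}-c^2\Delta_{(m,n+1)}\big)\qquad(t\in\R).
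\]
As before, row $n$ is good. By downward induction, all rows $n\ge1$ are good.

The last assertion is (\ref{bdd}), applied to the columns.
\end{proof}

\begin{remark}
The restriction $m_0\ge1$ is necessary, and should also be imposed in \cite[Theorem 4.7]{CuYo}. Indeed, $W:=shift(\sqrt{2/3},\sqrt{2/3},\sqrt{3/4},\sqrt{4/5},\dots)$ is quadratically hyponormal \cite{Cu}. If $U_+$ is the unweighted shift, then $(W\otimes I,I\otimes U_+)$ is hyponormal with $T_2$ subnormal, but it is not horizontally flat.
\end{remark}

\section{Propagation in the Polynomially Hyponormal Case}\label{secpoly}

In this section we replace all the hypotheses of Theorem \ref{main} on $\T$ by polynomial hyponormality. We do so through a result on arbitrary operators. Franks \cite{Fr} proved that a commuting tuple is subnormal when all polynomials in it are subnormal; our argument includes a proof of that fact.

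\begin{theorem}\label{poly}
For a commuting tuple $\T\equiv(T_1,\dots,T_d)$ on a Hilbert space $\mathcal H$, $d\ge1$, the following are equivalent:\newline
(i) $\T$ is subnormal;\newline
(ii) $p(\T)$ is hyponormal for every polynomial $p$;\newline
(iii) $p(\T)$ is paranormal for every polynomial $p$;\newline
(iv) $|\langle p(\T)^2y,y\rangle|\le\|p(\T)y\|^2$ for every polynomial $p$ and every $y\in\mathcal H$.
\end{theorem}

The plan is to represent $\Lambda_x$ by a distribution, and then to test it against an approximate identity made of functions $|g|^2(\re p)^2$. Observe that (iv) passes to entire functions $p$, since Taylor polynomials in $\T$ converge in norm. We need three lemmas.

\begin{lemma}\label{dist}
Assume (iv). For each $x\in\mathcal H$ there is a distribution $\mu_x$ on $\C^d$, supported in a closed ball that does not depend on $x$, such that
\begin{equation}\label{rep}
\mu_x(f\bar g)=\langle f(\T)x,g(\T)x\rangle\qquad(f,g\text{ entire}).
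\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\in\C^d$, write $\lambda\cdot\T:=\sum_l\lambda_lT_l$ and put
\[
\Phi(\lambda):=\langle e^{\lambda\cdot\T}x,e^{-\lambda\cdot\T}x\rangle=\sum_{i,j\in\Zp^d}\frac{\lambda^i(-\bar\lambda)^j}{i!\,j!}\langle\T^ix,\T^jx\rangle .
\]
Taking $p=e^{\lambda\cdot z}$ and $y=e^{-\lambda\cdot\T}x$ in (iv), we obtain $|\Phi(\lambda)|\le\|x\|^2$.

Write $\lambda=\sigma+i\tau$ and $\bar\lambda=\sigma-i\tau$. The series then extends $\Phi$ from $\R^{2d}$ to an entire function of $\zeta=(\sigma,\tau)\in\C^{2d}$. It satisfies $|\Phi(\zeta)|\le\|x\|^2e^{C|\zeta|}$, with $C$ depending only on $\T$. For $\xi,\eta\in\R^{2d}$, the function $t\mapsto\Phi(\xi+t\eta)$ has exponential type at most $C|\eta|$ and is bounded by $\|x\|^2$ on $\R$. The Phragm\'en--Lindel\"of principle \cite[Theorem 6.2.4]{Bo} therefore gives
\[
|\Phi(\xi+i\eta)|\le\|x\|^2e^{C|\eta|}.
\]
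By the Paley--Wiener--Schwartz Theorem \cite[Theorem 7.3.1]{Ho}, an entire function with this bound is the Fourier transform of a distribution supported in the ball of radius $C$. Now $e^{\lambda\cdot z-\bar\lambda\cdot\bar z}=e^{2i(\sigma\cdot\im z+\tau\cdot\re z)}$ for real $\sigma,\tau$. After a linear change of variables, we thus have a distribution $\mu_x$, supported in a fixed ball, with
\[
\Phi(\lambda)=\mu_x\big(e^{\lambda\cdot z-\bar\lambda\cdot\bar z}\big).
\]
Comparison of Taylor coefficients gives $\mu_x(z^i\bar z^j)=\langle\T^ix,\T^jx\rangle$. The Taylor polynomials of an entire function converge locally uniformly with all derivatives, so (\ref{rep}) follows.
\end{proof}

\begin{lemma}\label{approx}
Let $\mu$ be a compactly supported distribution on $\C^d$, and let $K_\nu\ge0$ be smooth functions with $c_\nu:=\int_{|z|<1}K_\nu>0$. Suppose that $\mu(K_\nu(\cdot-a))\ge0$ for all $a$ and $\nu$, and that
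\begin{equation}\label{conc}
\lim_{\nu\to\infty}\frac1{c_\nu}\int_{\delta\le|z|\le M}K_\nu=0\qquad(0<\delta<M<\infty).
\end{equation}
Then $\mu$ is a positive measure.
\end{lemma}

\begin{proof}
Let $0\le\psi\in C_c^\infty(\C^d)$. By (\ref{conc}), $c_\nu^{-1}\int_{|z|<\delta}K_\nu\to1$ for every $\delta>0$. For $z$ in a compact set, $(\psi*K_\nu)(z)$ involves only the values of $K_\nu$ on a fixed ball. Hence $c_\nu^{-1}\psi*K_\nu\to\psi$ locally uniformly. The same holds for all derivatives, since they can be put on $\psi$. Therefore
\[
\mu(\psi)=\lim_\nu c_\nu^{-1}\mu(\psi*K_\nu)=\lim_\nu c_\nu^{-1}\int\psi(a)\,\mu(K_\nu(\cdot-a))\,da\ge0 .
\]
A positive distribution is a positive measure.
\end{proof}

The next lemma is the heart of the proof. Quadratic holomorphic phases were used to localize at a point, in a different problem, by Bukhgeim \cite{Bu}.

\begin{lemma}\label{kernel}
On $\C$, let
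\[
q(z):=\int_0^ze^{\zeta^2}d\zeta,\qquad K(z):=\big|e^{-z^2}\big|^2\,(\re q(z))^2 .
\]
Then $K(1)>0$ and $K(z)\le2/|z|^2$. The functions $K_\nu(z):=K(\nu z)$ satisfy (\ref{conc}).
\end{lemma}

\begin{proof}
Let $z=s+it$, and integrate from $0$ to $it$ and then from $it$ to $z$. The first segment contributes a purely imaginary number, so
\[
\re q(z)=\int_0^se^{r^2-t^2}\cos(2rt)\,dr .
\]
Since $|e^{-z^2}|=e^{t^2-s^2}$, we have $K=\kappa^2$, where
\[
\kappa(s,t):=\int_0^se^{r^2-s^2}\cos(2rt)\,dr .
\]
Clearly $\kappa(1,0)>0$. As $\kappa$ is odd in $s$, we may assume $s>0$. From $r^2-s^2\le s(r-s)$ on $[0,s]$ we get $|\kappa|\le1/s$. For $t\ne0$, integration by parts gives
\[
|\kappa|=\frac1{2|t|}\Big|\sin(2st)-\int_0^s2re^{r^2-s^2}\sin(2rt)\,dr\Big|\le\frac1{|t|}.
\]
Thus $K\le1/\max(s^2,t^2)\le2/|z|^2$.

The quotient in (\ref{conc}) equals
\[
\int_{\delta\nu\le|z|\le M\nu}K\,dA\ \Big/\int_{|z|<\nu}K\,dA .
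\]
The numerator is at most $4\pi\log(M/\delta)$. If $\int_\C K\,dA=\infty$, the denominator tends to infinity. Otherwise the numerator tends to $0$ and the denominator has a positive limit. In either case (\ref{conc}) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
The implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are standard. One can also go directly from (ii) to (iv): if $S$ is hyponormal, then $|\langle S^2y,y\rangle|=|\langle Sy,S^*y\rangle|\le\|Sy\|^2$.

Assume (iii), and let $S:=p(\T)$ and $\varphi(t):=\|e^{tS}y\|^2$ for $t\in\R$. Paranormality is preserved by norm limits, so
\[
\varphi(t)\le\|e^{2tS}y\|\,\|y\|\le\tfrac12(\varphi(2t)+\varphi(0)).
\]
Hence $0\le\varphi''(0)=2\|Sy\|^2+2\re\langle S^2y,y\rangle$. Replacing $S$ by $e^{i\theta}S$ gives (iv).

Now assume (iv), and let $\mu_x$ be as in Lemma \ref{dist}.

\smallskip\noindent\textbf{Step 1}: \textit{$\mu_x$ is a positive measure when $d=1$.} Let $p,g$ be entire, $S:=p(T_1)$ and $y:=g(T_1)x$. We have
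\[
4|g|^2(\re p)^2=p^2g\,\bar g+2\,pg\,\overline{pg}+g\,\overline{p^2g}.
\]
By (\ref{rep}) and (iv),
\begin{equation}\label{key}
\mu_x\big(|g|^2(\re p)^2\big)=\tfrac12\big(\|Sy\|^2+\re\langle S^2y,y\rangle\big)\ge0 .
\end{equation}
With $p(z)=q(\nu(z-a))$ and $g(z)=e^{-\nu^2(z-a)^2}$, this says that $\mu_x(K_\nu(\cdot-a))\ge0$. Lemmas \ref{approx} and \ref{kernel} now apply.

\smallskip\noindent\textbf{Step 2}: \textit{$\mu_x$ is a positive measure for every $d$.} Let $p$ be a polynomial. The single operator $p(\T)$ satisfies (iv). By Step 1, the numbers $\langle p(\T)^ix,p(\T)^jx\rangle$ are the moments of a compactly supported positive measure on $\C$. They are also the moments of the compactly supported distribution $\phi\mapsto\mu_x(\phi\circ p)$. Such distributions are determined by their moments, so $\mu_x(\phi\circ p)\ge0$ for all smooth $\phi\ge0$.

Take $p=\prod_l(z_l-a_l)$ and $\phi(\zeta)=(\epsilon+|\zeta|^2)^{-1}$, with $\epsilon=1/\nu$. Then $\mu_x(L_\nu(\cdot-a))\ge0$, where
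\[
L_\nu(z):=(\epsilon+t_1\cdots t_d)^{-1},\qquad t_l:=|z_l|^2 .
\]
We check (\ref{conc}) for $L_\nu$, integrating in the variables $t_l$. On $|z|\le M$ we have $\prod_l(\epsilon+t_l)\le C_M(\epsilon+\prod_lt_l)$, and on $|z|\ge\delta$ some $t_l$ is at least $\delta^2/d$. Hence
\[
\int_{\delta\le|z|\le M}L_\nu=O\big((\log\nu)^{d-1}\big).
\]
The region where $\epsilon^{1/d}\le t_l<1/d$ for all $l$ lies in the unit ball, and there $L_\nu\ge(2t_1\cdots t_d)^{-1}$. So $\int_{|z|<1}L_\nu\ge c(\log\nu)^d$ for some $c>0$ and all large $\nu$. Thus Lemma \ref{approx} applies.

\smallskip\noindent\textbf{Step 3}: \textit{$\T$ is subnormal.} By polarization we obtain complex measures $\mu_{x,y}$, on a fixed ball, with $\int z^i\bar z^jd\mu_{x,y}=\langle\T^ix,\T^jy\rangle$. They are determined by their moments, hence sesquilinear in $(x,y)$. Also $\mu_{x,x}=\mu_x$ is positive with mass $\|x\|^2$. So $\mu_{x,y}=\langle F(\cdot)x,y\rangle$ for a positive operator-valued measure $F$ of total mass $I$.

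By Naimark's Dilation Theorem, $F=P_{\mathcal H}E|_{\mathcal H}$ for a spectral measure $E$ on the ball, acting on a larger space. The operators $N_l:=\int z_l\,dE$ are normal and commute. For $x\in\mathcal H$ we have $P_{\mathcal H}N_lx=T_lx$ and $\|N_lx\|^2=\int|z_l|^2d\mu_x=\|T_lx\|^2$. Therefore $N_lx=T_lx$, which proves (i).
\end{proof}

\begin{corollary}\label{polyflat}
Let $\T$ be a polynomially hyponormal $2$-variable weighted shift. If $\alpha_{(m,n)}=\alpha_{(m+1,n)}$ for some $m,n\ge0$, then $\T$ is horizontally flat.
\end{corollary}

\begin{proof}
By Theorem \ref{poly}, $\T$ is subnormal. Proposition \ref{choi}(i) gives $\alpha_{(1,n)}=\alpha_{(2,n)}$, and Theorem \ref{main}(i) applies.
\end{proof}

\section{Weakly $k$-hyponormal Weighted Shifts}

In this section we prove that Theorem \ref{main}, Theorem \ref{poly} and Corollary \ref{polyflat} are optimal. The first result shows that Choi's theorem has no analogue for weakly $k$-hyponormal pairs, however large $k$ is.

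\begin{theorem}\label{examples}
Let $k\ge1$ and $J\subseteq\Zp$. There is a weakly $k$-hyponormal $2$-variable weighted shift, with $T_1$ subnormal, whose $n$-th row has all weights equal to $1$ if $n\in J$, and has strictly increasing weights if $n\notin J$. Moreover:\newline
(i) if $J$ is finite, $T_2$ can also be taken subnormal;\newline
(ii) if $J=\{n:n\ge N\}$, the tuple $(T_1,\dots,T_1^l,T_2,\dots,T_2^k)$ can also be taken hyponormal for every $l$.
\end{theorem}

\begin{proof}
Let $0<\epsilon\le1$, and choose numbers $0\le h_n\le\epsilon2^{-n}$ with $h_n=0$ exactly when $n\in J$. Define $\T$ by its moments:
\begin{equation}\label{mom}
(1+h_0)\gamma_{(m,n)}:=\frac1{n+1}+2^{-m}h_n .
\end{equation}
The weights satisfy $\alpha_{(m,n)}^2\le1$ and $\beta_{(m,n)}^2\le2$. Row $n$ is subnormal, with Berger measure proportional to $\frac1{n+1}\delta_1+h_n\delta_{1/2}$, so the rows are as stated.

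Let $\|\cdot\|_\out$ and $\|\cdot\|_\inn$ be the $L^2$ norms for normalized arc length on $|z|=1$ and $|z|^2=\frac12$. For an analytic polynomial $v$ we have $\|v\|_\inn\le\|v\|_\out$. Consider a finite sum
\[
u=\sum_{i\ge0}\sum_{j=0}^ku_{ij}\,w^i\bar w^j,\qquad u_{ij}\in\C[z,\bar z],
\]
with $u_{ij}:=0$ for $i<0$, and assume that
\begin{equation}\label{hol}
\|u_{ij}\|_\inn\le\|u_{ij}\|_\out\qquad(j\ge1).
\end{equation}
By (\ref{mom}), $(1+h_0)\Lambda(|u|^2)=A+B$, where
\[
A:=\sum_{r\ge-k}\int_0^1t^r\Big\|\sum_ju_{r+j,j}t^j\Big\|_\out^2dt,\qquad
B:=\sum_{r\ge-k}\sum_{j,j'}h_{r+j+j'}\langle u_{r+j,j},u_{r+j',j'}\rangle_\inn .
\]
Put $Q:=\sum_{i,j}2^{-i}\|u_{ij}\|_\out^2$. Below, $c$ and $C$ are positive constants depending only on $k$. On $[\frac12,1]$ we have $t^r\ge2^{-k-r}$, and $1,t,\dots,t^k$ are linearly independent there. Hence $A\ge cQ$.

The terms of $B$ with $j=j'=0$ add up to $B_0:=\sum_ih_i\|u_{i0}\|_\inn^2$. The terms with $j,j'\ge1$ have total modulus at most $k\epsilon Q$, by (\ref{hol}) and the bound $h_{r+j+j'}\le\epsilon2^{-(r+j)/2}2^{-(r+j')/2}$. The remaining terms have total modulus at most
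\[
X:=2\sum_{i\ge0}\sum_{j=1}^kh_{i+j}\,\langle|u_{i0}|,|u_{i+j,j}|\rangle_\inn .
\]
Thus, once we know that
\begin{equation}\label{goal}
X\le B_0+C\epsilon Q,
\end{equation}
we have $\Lambda(|u|^2)\ge0$ provided $\epsilon$ is small in terms of $k$. By Lemma \ref{dict}, there are two kinds of $u$ to consider.

\smallskip\noindent\textbf{Case 1}: $u=f+\bar pg$ with $\deg p\le k$. Write $p=\sum p_j(z)w^j$, $f=\sum f_i(z)w^i$ and $g=\sum g_i(z)w^i$. Then $u_{i0}=f_i+\bar p_0g_i$, and $u_{ij}=\bar p_jg_i$ for $j\ge1$. Since $|\bar p_jg_i|=|p_jg_i|$, (\ref{hol}) holds.

Let $\tilde p(z):=\overline{p_0(1/\bar z)}$, $v_i:=f_i+\tilde pg_i$ and $D:=\bar p_0-\tilde p$, so that $u_{i0}=v_i+Dg_i$. Now $z^kv_i$ is an analytic polynomial, and $v_i=u_{i0}$ on $|z|=1$. Therefore
\begin{equation}\label{vi}
\|v_i\|_\inn\le2^{k/2}\|u_{i0}\|_\out .
\end{equation}
For $j\ge1$ we have $|Dg_i|\,|u_{i+j,j}|=|Dg_{i+j}|\,|u_{ij}|$, and so
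\[
|u_{i0}|\,|u_{i+j,j}|\le|v_i|\,|u_{i+j,j}|+|v_{i+j}|\,|u_{ij}|+|u_{i+j,0}|\,|u_{ij}| .
\]
By (\ref{hol}) and (\ref{vi}), the first two terms contribute at most $C\epsilon Q$ to $X$. The third contributes at most
\[
\sum_{i\ge0}\sum_{j=1}^kh_{i+j}\Big(\frac1k\|u_{i+j,0}\|_\inn^2+k\|u_{ij}\|_\out^2\Big)\le B_0+k\epsilon Q .
\]
This proves (\ref{goal}), so $\T$ is weakly $k$-hyponormal.

\smallskip\noindent\textbf{Case 2}: $J=\{n:n\ge N\}$ and $u=f+\sum_{s=1}^l\bar z^sg_s+\sum_{j=1}^k\bar w^jG_j$, with $f,g_s,G_j$ analytic polynomials. Here we choose $h_n:=\epsilon2^{-n}$ for $n<N$, so that $(h_n)$ is nonincreasing. For $j\ge1$ the $u_{ij}$ are analytic, so (\ref{hol}) holds, and
\[
X\le\sum_{i\ge0}\sum_{j=1}^k\Big(\frac{h_i}k\|u_{i0}\|_\inn^2+kh_{i+j}\|u_{i+j,j}\|_\out^2\Big)\le B_0+k\epsilon Q .
\]
This proves (ii).

\smallskip
For (i), take
\[
h_n:=\epsilon'2^{-n}\prod_{s\in J}(n-s)^2\Big/\prod_{s=1}^{2|J|+1}(n+s),
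\]
which is at most $\epsilon2^{-n}$ if $\epsilon'>0$ is small. By partial fractions, $h_n=\epsilon'\int_0^{1/2}t^nP(t)\,dt$ for a real polynomial $P$ depending only on $J$. The moments of column $m$ are then proportional to those of $(1+\epsilon'2^{-m}P\chi_{[0,1/2]})\,dt$ on $[0,1]$. For small $\epsilon'$, this measure is positive for every $m$. Hence $T_2$ is subnormal.
\end{proof}

\begin{corollary}
Let $k\ge1$.\newline
(a) In Theorem \ref{main}, one cannot replace $o(|\lambda|^2)$ by $O(|\lambda|^2)$. Nor can one replace (i) or (ii) by the hyponormality of $(T_1,\dots,T_1^k,T_2,\dots,T_2^k)$.\newline
(b) In Theorem \ref{main}(i) and in Corollary \ref{polyflat}, the hyponormality (resp.\ polynomial hyponormality) of $\T$ cannot be replaced by weak $k$-hyponormality, even if $T_1$ and $T_2$ are both subnormal.
\end{corollary}

\begin{proof}
For (a), use Theorem \ref{examples}(ii) with $N=2$. Row $2$ is constant and row $1$ is not. By (\ref{Phi}) and (\ref{mom}), the function $\Phi$ of each column is a multiple of that of the Bergman shift, which is bounded, plus a polynomial of degree one in $|\lambda|^2$. For (b), use Theorem \ref{examples}(i) with $J=\{1\}$.
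\end{proof}

Finally, we show that the degree cannot be bounded in Theorem \ref{poly}, even for a single weighted shift. Cubically hyponormal shifts that are not $2$-hyponormal were found in \cite{JuPa}, and weakly $4$-hyponormal shifts that are not $3$-hyponormal in \cite{CuLe}.

\begin{theorem}\label{onevar}
For $0<\epsilon<1$, let $W(\epsilon)$ be the weighted shift with moments $\gamma_n=(1+2^{-n})/(2-\epsilon)$, $n\ge1$. Then $W(\epsilon)$ is not $2$-hyponormal. For each $k$, it is weakly $k$-hyponormal when $\epsilon$ is small enough.
\end{theorem}

\begin{proof}
With the norms used above,
\begin{equation}\label{last}
(2-\epsilon)\Lambda(|u|^2)=\|u\|_\out^2+\|u\|_\inn^2-\epsilon|u(0)|^2 .
\end{equation}
This is negative for $u=(|z|^2-1)(|z|^2-\frac12)$, so $W(\epsilon)$ is not $2$-hyponormal, by Lemma \ref{dict}.

Let $u=f+\bar pg$, where $p$ is nonconstant of degree at most $k$, and let $M^2:=\|u\|_\out^2+\|u\|_\inn^2$. It suffices to prove $|u(0)|\le CM$, with $C$ depending only on $k$. We may assume $p=\sum_{j=1}^ka_jz^j$ with $\max|a_j|=1$, so that $u(0)=f(0)$. For $\rho\in\{1,\frac12\}$, the polynomial
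\[
V_\rho:=z^kf+g\sum_{j=1}^k\bar a_j\rho^jz^{k-j}
\]
equals $z^ku$ on $|z|^2=\rho$. Hence $\|V_\rho\|_\inn\le M$, and $|V_\rho|\le CM$ on $|z|\le\frac12$.

Now $V_1-V_{1/2}=Pg$, where $P:=\sum_j\bar a_j(1-2^{-j})z^{k-j}$ ranges over a compact set of nonzero polynomials. By compactness, there is $c>0$ such that each such $P$ satisfies $|P|\ge c$ on some circle $|z|=r$ with $\frac14\le r\le\frac12$. On that circle $|g|\le CM$, and then $|f|\le CM$ by the formula for $V_1$. The maximum principle gives $|f(0)|\le CM$.
\end{proof}

\begin{remark}
The function of Lemma \ref{kernel} shows directly that no single $\epsilon$ works for all $k$. By (\ref{last}), $(2-\epsilon)\Lambda(K(\nu z+1))=O(\nu^{-2})-\epsilon K(1)$, which is negative for large $\nu$. By the computation in (\ref{key}), $q(\nu W(\epsilon)+I)$ is then not hyponormal.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ag} J. Agler, Hypercontractions and subnormality, \textit{J. Operator Theory} 13 (1985), 203--217.
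\bibitem{Bo} R. P. Boas, \textit{Entire Functions}, Academic Press, 1954.
\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, \textit{J. Inverse Ill-Posed Probl.} 16 (2008), 19--33.
\bibitem{Ch} Y. B. Choi, A propagation of quadratically hyponormal weighted shifts, \textit{Bull. Korean Math. Soc.} 37 (2000), 347--352.
\bibitem{Con} J. B. Conway, \textit{The Theory of Subnormal Operators}, Amer. Math. Soc., 1991.
\bibitem{Cu} R. E. Curto, Quadratically hyponormal weighted shifts, \textit{Integral Equations Operator Theory} 13 (1990), 49--66.
\bibitem{CEEZ} R. E. Curto, A. Ech-charyfy, H. El Azhar and E. H. Zerouali, Propagation phenomena for operator-valued weighted shifts, arXiv:2604.05370.
\bibitem{CuLe} R. E. Curto and S. H. Lee, Quartically hyponormal weighted shifts need not be $3$-hyponormal, \textit{J. Math. Anal. Appl.} 314 (2006), 455--463.
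\bibitem{CLY} R. E. Curto, S. H. Lee and J. Yoon, Which $2$-hyponormal $2$-variable weighted shifts are subnormal?, \textit{Linear Algebra Appl.} 429 (2008), 2227--2238.
\bibitem{CuPu1} R. E. Curto and M. Putinar, Existence of non-subnormal polynomially hyponormal operators, \textit{Bull. Amer. Math. Soc.} 25 (1991), 373--378.
\bibitem{CuPu2} R. E. Curto and M. Putinar, Nearly subnormal operators and moment problems, \textit{J. Funct. Anal.} 115 (1993), 480--497.
\bibitem{CuYo} R. E. Curto and J. Yoon, Propagation phenomena for hyponormal $2$-variable weighted shifts, arXiv:math/0610889.
\bibitem{DPW} Y. Duan, S. Pang and S. Wang, Propagation phenomena for mono-weakly hyponormal operator pairs, \textit{Oper. Matrices} (2019).
\bibitem{Fr} E. Franks, Polynomially subnormal operator tuples, \textit{J. Operator Theory} 31 (1994), 219--228.
\bibitem{Ho} L. H\"ormander, \textit{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
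\bibitem{JuPa} I. B. Jung and S. S. Park, Cubically hyponormal weighted shifts and their examples, \textit{J. Math. Anal. Appl.} 247 (2000), 557--569.
\bibitem{KiYo} J. Kim and J. Yoon, Flat phenomena of $2$-variable weighted shifts, \textit{Linear Algebra Appl.} (2015).
\bibitem{McCP} S. McCullough and V. Paulsen, A note on joint hyponormality, \textit{Proc. Amer. Math. Soc.} 107 (1989), 187--195.
\bibitem{Ro} M. Rosenblum, On a theorem of Fuglede and Putnam, \textit{J. London Math. Soc.} 33 (1958), 376--377.
\bibitem{Sta} J. Stampfli, Which weighted shifts are subnormal?, \textit{Pacific J. Math.} 17 (1966), 367--379.
\end{thebibliography}
\end{document}
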